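\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{question}{Question}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Cr}{\mathrm{Cr}}
\newcommand{\Fam}{\mathcal{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\Tr}{\mathrm{Tr}}

\title{Stable conjugacy classes of elements of any finite order\\ in a Cremona group of fixed rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that for every $d\geq 17$ and every $n\geq 2$, the complex Cremona group of rank $d$ contains continuum many elements of order $n$ which are pairwise non-conjugate, and remain so after adding any number of variables. The quotients of $\PP^d$ by these elements are not retract rational, although all their powers of smaller order are linearizable. More generally, the linearizable subgroups of a finite group $G\subset\mathrm{GL}(m,\C)$ can be prescribed arbitrarily, for a suitable birational action of $G$ in dimension $m+16$.
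\end{abstract}

\section{Introduction}

The \emph{Cremona group of rank $d$}, denoted by $\Cr_d$, is the group of birational self-maps of the complex projective space $\PP^d$. An element or a subgroup is \emph{linearizable} if it can be conjugated into $\mathrm{PGL}(d+1,\C)$. Acting trivially on new variables gives inclusions $\Cr_d\subset\Cr_{d+1}\subset\cdots$. One says \emph{stably conjugate}, or \emph{stably linearizable}, when the property holds in some $\Cr_N$ with $N\geq d$. We are concerned with the following problem.

\begin{question}\label{Q}
Fix the rank $d$. How many conjugacy classes, and how many stable conjugacy classes, do the elements of order $n$ of $\Cr_d$ form? Is there only one when $n$ is a large prime?
\end{question}

For the plane, the case of prime order is due to Bayle, Beauville, de Fernex and Blanc \cite{BaB,deF,BeB}, and the conjugacy classes were counted for every $n$ by Blanc \cite{Bl1}. There are infinitely many if $n$ is even or $n=3,5$, but only the linear one if $n$ is odd and different from $3,5,9,15$. Moreover, an element of finite order of $\Cr_2$ is linearizable as soon as its powers of prime order are \cite{Bl2}. Stable conjugacy in prime order was studied by Bogomolov and Prokhorov \cite{BP}.

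In higher rank, Popov \cite{Pop} gave an involution of $\PP^3$ which lies in no connected algebraic subgroup of any $\Cr_N$. For large primes, the general theory points towards linearity: if $p$ is large with respect to $d$, every finite $p$-subgroup of $\Cr_d$ is abelian and has a fixed point on each smooth projective model \cite{PS,Bir}. In the constructions of stably irrational quotients by $p$-groups that we know of, the dimension grows with $p$; it is for instance $r(p+1)$ for the actions of $(\mathbb{Z}/p)^r$ in \cite[\S 12]{HBI}.

We answer Question \ref{Q} for all $n$ in every rank $d\geq 17$.

\begin{theorem}\label{Thm:Cyclic}
Let $d\geq 17$ and $n\geq 2$. The elements of order $n$ of $\Cr_d$ form continuum many conjugacy classes, and continuum many stable conjugacy classes.

More precisely, there are continuum many elements $g\in\Cr_d$ of order $n$ such that:
\begin{enumerate}
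\item the quotients $\PP^d/\langle g\rangle$ are not retract rational, and no two of them are stably birational;
\item every power of $g$ of order less than $n$ is linearizable.
\end{enumerate}
\end{theorem}

This is a special case of a statement on all finite groups. A \emph{family} of subgroups of $G$ is a non-empty set of subgroups, closed under conjugation and under passing to subgroups. The linearizable subgroups of a birational action form a family. We show that they satisfy no other constraint, and that this costs a number of extra variables which does not depend on $G$.

\begin{theorem}\label{Thm:General}
Let $G\subset\mathrm{GL}(m,\C)$ be a finite group, with $m\geq 1$, and let $\Fam$ be a family of subgroups of $G$ with $G\notin\Fam$. There are continuum many embeddings $\rho\colon G\to\Cr_{m+16}$ such that:
\begin{enumerate}
\item for $H\in\Fam$, the restriction of $\rho$ to $H$ is conjugate to the linear action on $\C^m\times\C^{16}$;
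\item for $H\notin\Fam$, the group $\rho(H)$ is not stably linearizable, the quotient $\PP^{m+16}/\rho(H)$ is not retract rational, and distinct embeddings give quotients which are not stably birational.
\end{enumerate}
\end{theorem}

Our varieties are fibred over a linear representation of $G$. The generic fibre has dimension $13$, and is rational as soon as it has a rational point. The main difficulty is to give it points over prescribed extensions of arbitrarily large degree, and over no smaller field, without increasing its dimension. We first do this for a curve of genus $5$ over a function field in one variable (Proposition \ref{Prp:Curve}). A norm identity then carries the solution to a rational base (Proposition \ref{Prp:Norm}). Finally, a degeneration turns the absence of points into the irrationality of the quotients (Proposition \ref{Prp:Degeneration}).

\begin{remark}
The last step follows the specialisation method for $R$-equivalence \cite{CTP}. Degenerating a fibration along a non-uniruled divisor of its base is also used by Gong, Liang and Xu \cite{GLX}, with the motivic volume of \cite{NS}. Deducing the variation of stable birational types from a degeneration is an idea of Shinder \cite{Shi}. Two recent results are related to Theorem \ref{Thm:General}: Scavia \cite{Sca} showed that versality is not detected on Sylow subgroups, and Fiammengo and L\"uders \cite{FL} found a variety which has unirational parametrisations of coprime degrees and is not retract rational.

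We do not claim that $17$ is optimal, and Theorem \ref{Thm:Cyclic} says nothing about the ranks $3\leq d\leq 16$.
\end{remark}

\section{Birational actions and their quotients}\label{Sec:Quot}

All fields contain $\C$. A faithful action of a finite group $G$ on a purely transcendental extension $K/\C$ of transcendence degree $d$ gives an embedding $G\to\Cr_d$, well defined up to conjugation. Its \emph{quotient} is any variety with function field $K^G$. Quotients are unirational, and stably conjugate actions have stably birational quotients.

A variety $Y$ is a \emph{rational retract} of a variety $T$ if there are rational maps $\iota\colon Y\dashrightarrow T$ and $\psi\colon T\dashrightarrow Y$ such that $\psi\circ\iota$ is defined and equal to the identity on a dense open subset of $Y$. It is \emph{retract rational} if one can take $T=\PP^N$. If $Y\times\PP^M$ is birational to $T\times\PP^N$, then $Y$ is a rational retract of $T\times \PP^N$, as one sees by embedding $Y$ as the slice over a general point of $\PP^M$.

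We shall need the following standard fact (compare \cite{CTS}).

\begin{lemma}\label{Lem:Chains}
Let $\pi\colon W\to M$ be a composition of blow-ups with smooth centres of a smooth complex variety, and let $F$ be a field. Two points of $W(F)$ with the same image $z\in M(F)$ are joined by a chain of morphisms $\PP^1_F\to\pi^{-1}(z)$, linked at $F$-points.
\end{lemma}

\begin{proof}
For a single blow-up, the fibre over a point with values in any field is a projective space over this field. Hence a morphism from $\PP^1_F$ lifts, because its generic point does, and two $F$-points of the same fibre are joined by a line. The lemma follows by induction on the number of blow-ups.
\end{proof}

\section{Linearizable subgroups -- The construction of the actions}

We start with a curve and its quaternionic analogue. In both examples $E$ is a field, $c=(c_1,\dots,c_4)\in (E^*)^4$ and $c_0=1$.

\begin{example}\label{Exa:Z}{\it -- Five squares in arithmetic progression}\\
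Let $Z_c\subset\PP^4_E$ be defined by the condition that $c_0w_0^2,\dots,c_4w_4^2$ be an arithmetic progression:
$$c_{j-1}w_{j-1}^2-2c_jw_j^2+c_{j+1}w_{j+1}^2=0,\qquad j=1,2,3.$$
A non-zero progression has at most one zero term. So any three columns of the matrix of coefficients are independent, and at most one coordinate vanishes at a point of $Z_c$. Therefore $Z_c$ is a smooth complete intersection of three quadrics, that is, a canonical curve of genus $5$.

We write $Z$ for the complex curve with $c=(1,1,1,1)$. The group $A=\{\pm1\}^4$ acts faithfully on $Z$ by changing the signs of $w_1,\dots,w_4$, and no point is fixed by the whole of $A$.
\end{example}

\begin{example}\label{Exa:X}{\it -- Five norms in arithmetic progression}\\
For $a,h\in E^*$, let $Q$ be the quaternion algebra $(h,a)$ over $E$. Its reduced norm is
$$N(x_0,x_1,x_2,x_3)=x_0^2-hx_1^2-ax_2^2+ahx_3^2.$$
Let $X(a,h,c)$ be the variety of $(u,y_1,\dots,y_4)\in\mathbb{A}^1\times Q^4$ such that
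$$c_jN(y_j)=1+ju\neq 0,\qquad j=1,\dots,4.$$
It is fibred over an open subset of the $u$-line in products of four smooth affine quadrics of dimension $3$. So it is smooth and geometrically irreducible, of dimension $13$.

Let $\overline{X}(a,h,c)\subset\PP(Q^5)=\PP^{19}_E$ be defined by the condition that the $c_jN(y_j)$, for $j=0,\dots,4$, form an arithmetic progression. Putting $y_0=1$ gives a morphism $X(a,h,c)\to\overline{X}(a,h,c)$.
\end{example}

The next proposition is a form of the classical projection of an intersection of quadrics from a linear subspace that it contains. See \cite{KP} for similar statements on Mukai varieties.

\begin{proposition}\label{Prp:Rational}
If $X=X(a,h,c)$ has an $E$-point, it is rational over $E$.
\end{proposition}

\begin{proof}
Let $(u_0,p_1,\dots,p_4)$ be such a point. Put $v=u-u_0$, $e_j=j/(1+ju_0)$ and $\xi_j=y_jp_j^{-1}-1$. The equations become $N(1+\xi_j)=1+e_jv$, that is,
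$$\Tr(\xi_j)+N(\xi_j)=e_jv,$$
where $\Tr$ is the reduced trace. For $v=0$, the $\xi_j$ vary independently on the quadric $N(1+\xi)=1$, which contains $-2$ and lies in no hyperplane. Hence, at the generic point of $X$, the element $\xi_1$ is invertible and $\xi_1,\dots,\xi_4$ form a basis of $Q$.

Put $z=\xi_1^{-1}$, $q_j=z\xi_j$ and $x=vN(z)$, so that $q_1=1$. Multiplying the equations by $N(z)$ gives
$$\Tr(\bar z q_j)=e_jx-N(q_j),\qquad j=1,\dots,4.$$
The $q_j$ form a basis and the trace form is non-degenerate. So this linear system expresses $z$ rationally in terms of $x,q_2,q_3,q_4$, and the same is then true of $v$ and the $\xi_j$. Thus $E(X)$, which has transcendence degree $13$, is generated by $13$ elements.
\end{proof}

\begin{proposition}\label{Prp:NoPoint}
Let $R$ be a regular local ring with fraction field $F$ and residue field $\kappa$. Let $a,h$ be part of a regular system of parameters, and let $c_1,\dots,c_4$ be units with residues $\bar c_j$. If $\overline{X}(a,h,c)$ has an $F$-point, then $Z_{\bar c}$ has a $\kappa$-point.
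\end{proposition}

\begin{proof}
The system of parameters defines a valuation of $F$ dominating $R$, with residue field $\kappa$, whose value group is free with basis the values of the parameters. The coefficients $(\pi_0,\dots,\pi_3)=(1,-h,-a,ah)$ of $N$ thus have distinct values modulo $2$.

Take an $F$-point, with coordinates $y_{j,i}$, where $0\leq j\leq4$ and $0\leq i\leq3$. Among the terms $\pi_iy_{j,i}^2$, choose one of least value, say $\pi_sy_{l,s}^2$. The terms with $i\neq s$ have strictly larger value. Let $w_j\in\kappa$ be the residue of $y_{j,s}/y_{l,s}$. Then $c_jN(y_j)/(\pi_sy_{l,s}^2)$ has residue $\bar c_jw_j^2$. These residues form an arithmetic progression, and $w_l=1$.
\end{proof}

From now on we fix $G$ and $\Fam$ as in Theorem \ref{Thm:General}, and write $V=\C^m$. We first solve our problem for the curves $Z_c$. The restriction to a curve in the proof is in the spirit of \cite{GHMS}.

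\begin{proposition}\label{Prp:Curve}
There exist a function field $\kappa$ in one variable over $\C$, a faithful action of $G$ on $\kappa$ over $\C$, and non-zero elements $\bar c_1,\dots,\bar c_4\in\kappa^G$ such that for each subgroup $H\subset G$,
$$Z_{\bar c}(\kappa^H)\neq\emptyset\iff H\in\Fam.$$
Moreover, no coordinate vanishes at a point of $Z_{\bar c}(\kappa)$.
\end{proposition}

\begin{proof}
Let $U$ be the disjoint union of three copies of the $G$-set $\coprod_{H\in\Fam}G/H$. A subgroup of $G$ fixes an element of $U$ if and only if it belongs to $\Fam$. The group $G\times A$ acts on $S=Z^U$, with $G$ permuting the factors and $A$ acting diagonally. It acts faithfully on the product of the factors indexed by a free orbit, and $U$ contains three free orbits. So the points with non-trivial stabiliser form a closed subset of codimension at least $3$.

Embed $S/(G\times A)$ in a projective space. Let $\Sigma_0$ be a general linear section of dimension $2$, and let $\Sigma\subset S$ be its inverse image. The group acts freely on $\Sigma$, and both surfaces are smooth. As $S\setminus\Sigma$ is a union of $\dim S-2$ affine open subsets, the Lefschetz theorem shows that $H^i(S,\C)\to H^i(\Sigma,\C)$ is bijective for $i\leq1$ and injective for $i=2$. In particular $\Sigma$ is connected.

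Pull back a Lefschetz pencil of $\Sigma_0$. We obtain a pencil $(C_t)_{t\in\PP^1}$ of connected curves on $\Sigma$, with at most nodes, on each of which $G\times A$ acts freely.

\medskip
{\it Claim: if $H\notin\Fam$ and $t$ is general, every $H$-invariant morphism $C_t\to Z$ is constant.}

For smooth $C_t$, the non-constant $H$-invariant morphisms $\varphi\colon C_t\to Z$ have bounded degree by the Hurwitz formula, and are finite in number by the theorem of de Franchis. Over a dense open subset of $\PP^1$ they therefore form a finite \'etale covering. Suppose that it is not empty.

Since $Z$ is canonically embedded, $\varphi$ is determined by $\varphi^*\colon H^1(Z,\C)\to H^1(C_t,\C)$. By the Picard--Lefschetz formula, the local monodromy of $H^1(C_t,\C)$ around any point of $\PP^1$ is unipotent. It permutes the finitely many maps $\varphi^*$, hence it fixes each of them. The covering is thus trivial, and any of its sections gives a dominant $H$-invariant rational map $\Sigma\dashrightarrow Z$.

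Pulling back from $Z$, we get two linearly independent $H$-invariant holomorphic $1$-forms on $\Sigma$ whose wedge product is zero. By the Lefschetz theorem they come from $H$-invariant forms $\omega,\omega'$ on $S$ with $\omega\wedge\omega'=0$. Write $\omega_k,\omega'_k\in H^0(Z,\Omega^1)$, for $k\in U$, for their components. Then
$$\omega_k\otimes\omega'_l=\omega'_k\otimes\omega_l\qquad\text{for all }k\neq l.$$
As $H$ fixes no element of $U$, at least two components $\omega_k,\omega_l$ are non-zero. The relation for this pair gives $\omega'_k=\mu\omega_k$ for some $\mu\in\C$. The relations involving $k$ then give $\omega'=\mu\omega$. This contradiction proves the claim.

\medskip
Let $C=C_t$ for a general $t$, and let $\kappa=\C(C)^A$. By Kummer theory there are non-zero functions $r_1,\dots,r_4\in\C(C)^G$ such that $A$ acts on $r_j$ through its $j$-th sign. Put $r_0=1$ and $\bar c_j=r_j^2\in\kappa^G$.

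An $A$-equivariant morphism $C\to Z$ is not constant, since $A$ has no fixed point on $Z$. So none of its coordinates vanishes identically. The map $(w_j)\mapsto(r_jw_j)$ therefore identifies $Z_{\bar c}(\kappa^H)$ with the set of $H$-invariant $A$-equivariant morphisms $C\to Z$. For $H\notin\Fam$ this set is empty by the claim. For $H\in\Fam$ it contains the projection to any factor of $Z^U$ fixed by $H$.
\end{proof}

We now realise $\kappa$ as a residue field on a linear representation. By Hilbert's Theorem 90, the invariants $(V\otimes\kappa)^G$ span $V\otimes\kappa$ over $\kappa$, so they are Zariski dense in it. Hence there is a $G$-equivariant rational map $C/A\dashrightarrow V$ whose image meets the locus where $G$ acts freely. By Galois theory its coordinates generate $\kappa$ over $\kappa^G$. Adding two generators of $\kappa^G$ over $\C$ and the function $0$, we obtain an equivariant map
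$$C/A\dashrightarrow V\times\C^3$$
which is birational onto its image. Here $G$ acts trivially on $\C^3$.

Let $L=\C(V\times\C^3)$, and let $(\OO,\mm)$ be the local ring of $V\times\C^3$ at the generic point of this image. It is regular of dimension $m+2\geq3$, with residue field $\kappa$. As $G$ acts freely near this point, the extensions $\OO^G\subset\OO^H\subset\OO$ are finite and \'etale for every $H\subset G$. So $\OO^H$ is a regular local ring with fraction field $L^H$ and residue field $\kappa^H$, and a regular system of parameters of $\OO^G$ is also one of $\OO^H$.

The points given by Proposition \ref{Prp:Curve} need not lift to $\OO$, since a unit with residue $1$ need not be a square. However, any finite set of such units consists of norms from one quadratic extension, which is defined over $L^G$ and ramified.

\begin{proposition}\label{Prp:Norm}
Let $\beta_1,\dots,\beta_e\in1+\mm$. There exists $h\in\OO^G$, with $h\in\mm\setminus\mm^2$, such that for every $i$ the equation
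$$x_0^2-hx_1^2=\beta_i$$
has a solution in $L^{G_i}$, where $G_i\subset G$ is the stabiliser of $\beta_i$.
\end{proposition}

\begin{proof}
We may assume that $e\geq 1$, and that the $\beta_i$ are distinct and permuted by $G$. For indeterminates $t,z_1,\dots,z_e$, consider
$$P=\prod_{s\in\{\pm1\}^e}(t-s_1z_1-\dots-s_ez_e).$$
This is a polynomial in $t,z_1^2,\dots,z_e^2$, symmetric in the $z_i^2$. The product of the factors with $s_i=1$ can be written $P_i+z_iR_i$, where $P_i$ and $R_i$ are polynomials in $t,z_1^2,\dots,z_e^2$ which are symmetric in the $z_l^2$ with $l\neq i$. Thus $P=P_i^2-z_i^2R_i^2$.

Substitute $\beta_i$ for $z_i^2$, for every $i$. We obtain $P\in\OO^G[t]$ and $P_i,R_i\in\OO^{G_i}[t]$ such that
$$P=P_i^2-\beta_iR_i^2.$$
Modulo $\mm$, the polynomial $P$ becomes $\prod_s(t-s_1-\dots-s_e)$, which has $e$ as a simple root. So $P(e)\in\mm$ and $P'(e)$ is a unit. If $P(e)\notin\mm^2$, put $t_0=e$. Otherwise put $t_0=e+\pi$, where $\pi$ is a regular parameter of $\OO^G$. In both cases $h=P(t_0)$ lies in $\mm\setminus\mm^2$. In particular $h$ is not a square in $\OO$, so $R_i(t_0)\neq0$, and
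$$\beta_i=\Big(\frac{P_i(t_0)}{R_i(t_0)}\Big)^2-h\Big(\frac{1}{R_i(t_0)}\Big)^2.$$
\end{proof}

\begin{example}\label{Exa:Actions}{\it -- The fields $K_\varepsilon$}\\
Lift each $\bar c_j$ to a unit $c_j\in\OO^G$. For every $H\in\Fam$, take a point of $Z_{\bar c}(\kappa^H)$ and normalise it by $w_0=1$. Lift the common difference of its progression to $u_H\in\OO^H$, and its other coordinates to units $w_{H,j}\in\OO^H$. Then the elements
$$\beta_{H,j}=\frac{1+ju_H}{c_jw_{H,j}^2}\in\OO^H,\qquad H\in\Fam,\quad j=1,\dots,4,$$
belong to $1+\mm$. Let $h$ be given by Proposition \ref{Prp:Norm} for all of them.

Next, choose a smooth projective model of $L^G$ in which $\OO^G$ is the local ring of a smooth curve. This model has dimension at least $4$. By Bertini's theorem, a general hypersurface section $D_G$ of large degree containing the curve is smooth and irreducible, and its canonical class is ample by adjunction. Its local equation $f\in\OO^G$ is independent of $h$ modulo $\mm^2$, because the twisted ideal sheaf of the curve is generated by its sections. Choose $a_0\in\OO^G$ such that $f,h,a_0$ are part of a regular system of parameters.

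For $\varepsilon\in\C$, we define the $L^G$-variety
$$X_\varepsilon=X\Big(a_0+\frac{\varepsilon}{f},\,h,\,c\Big),$$
and we let $K_\varepsilon=L(X_\varepsilon)$ be its function field over $L$. The group $G$ acts faithfully on $K_\varepsilon$ through its action on $L$, and $K_\varepsilon^H=L^H(X_\varepsilon)$ for every $H\subset G$.
\end{example}

\begin{proposition}\label{Prp:Linear}
For every $\varepsilon\in\C$ and every $H\in\Fam$, the field $K_\varepsilon$ is $H$-equivariantly isomorphic to $\C(V\times\C^{16})$. In particular it is rational, and it defines an embedding $\rho_\varepsilon\colon G\to\Cr_{m+16}$.
\end{proposition}

\begin{proof}
Write $\beta_{H,j}=x_{0,j}^2-hx_{1,j}^2$ with $x_{0,j},x_{1,j}\in L^H$. Then
$$u=u_H,\qquad y_j=w_{H,j}\cdot(x_{0,j},x_{1,j},0,0)$$
is an $L^H$-point of $X_\varepsilon$. By Proposition \ref{Prp:Rational}, we have $L^H(X_\varepsilon)=L^H(t_1,\dots,t_{13})$. Hence $K_\varepsilon=L(t_1,\dots,t_{13})$, where the $t_i$ are algebraically independent over $L$ and fixed by $H$. The last assertion is the case $H=\{1\}$.
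\end{proof}

\section{Non-linearizable subgroups -- The proofs of Theorems \ref{Thm:Cyclic} and \ref{Thm:General}}

Fix a subgroup $H\notin\Fam$. The prime ideal $f\OO^H$ defines a prime divisor of $(V\times\C^3)/H$. Let $B^0$ be an affine neighbourhood of its generic point $\eta$. We take it so small that $B^0$ is smooth, that $f$ is regular and defines a smooth irreducible divisor $D$, and that $a_0$, $1-a_0$, $h$ and the $c_j$ are regular and invertible. Let $F=\C(D)$; this is the fraction field of $\OO^H/(f)$. We also regard $\eta$ as an $F$-point of $B^0$.

\begin{lemma}\label{Lem:D}
The variety $D$ is not uniruled, and the variety $\overline{X}(a_0,h,c)$ over $F$ has no $F$-point.
\end{lemma}

\begin{proof}
The field $F$ is a finite extension of $\C(D_G)$, and $D_G$ is of general type. This proves the first assertion. The ring $\OO^H/(f)$ is regular with residue field $\kappa^H$, and $a_0,h$ are part of a regular system of parameters of it. The second assertion thus follows from Propositions \ref{Prp:NoPoint} and \ref{Prp:Curve}.
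\end{proof}

The equations of $X_\varepsilon$ define a smooth variety $\mathcal{Y}$ over the open subset of $(B^0\setminus D)\times\C$ where $a_0+\varepsilon/f\neq0$, with $\varepsilon$ as the coordinate on $\C$. Its fibre $Y_\varepsilon$ over a point of $\C$ has function field $K_\varepsilon^H$. So it is a model of $\PP^{m+16}/\rho_\varepsilon(H)$.

\begin{proposition}\label{Prp:Degeneration}
Let $T$ be a smooth projective unirational complex variety. There are at most countably many $\varepsilon\in\C$ such that $Y_\varepsilon$ is a rational retract of $T$.
\end{proposition}

\begin{proof}
The family $\mathcal{Y}\to\C$ and the variety $T$ are defined over a countable algebraically closed subfield $k_0\subset\C$. Suppose that $Y_{\varepsilon_0}$ is a rational retract of $T$ for some $\varepsilon_0\notin k_0$. We will derive a contradiction.

There is a $k_0$-isomorphism from $\C$ to an algebraic closure of $\C(\varepsilon)$ which sends $\varepsilon_0$ to the indeterminate $\varepsilon$. So the geometric generic fibre of $\mathcal{Y}\to\C$ is a rational retract of $T$, by maps defined over a finite extension of $\C(\varepsilon)$. Write this extension as $\C(\Delta)$, where $\Delta$ is a smooth projective curve, and let $Y$ be the generic fibre extended to $\C(\Delta)$. We have rational maps
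$$Y\overset{\iota}{\dashrightarrow}T_{\C(\Delta)}\overset{\psi}{\dashrightarrow}Y$$
whose composition is the identity. Let $0\in\Delta$ be a zero of $\varepsilon$.

Let $B$ be a projective compactification of $B^0$, and let $\overline{D}\subset B$ be the closure of $D$. The projection to $B^0$, the function $\varepsilon/f$ and the coordinates $(1,y_1,\dots,y_4)$ give a morphism $Y\to B\times\PP^1\times\PP^{19}$. Composing it with $\psi$ gives a rational map on $T\times\Delta$. By Hironaka's theorem there is a composition $\pi\colon W\to T\times\Delta$ of blow-ups with smooth centres, which is an isomorphism over the domain of this map, and which turns it into a morphism
$$(b,\lambda,y)\colon W\to B\times\PP^1\times\PP^{19}.$$
The generic point of $W$ maps to $Y$. Hence $\lambda\cdot(f\circ b)=\varepsilon$ in $\C(W)$. For the same reason, wherever $b\in B^0$ and $\lambda\neq\infty$, the point $y$ satisfies the three equations of $\overline{X}\big(a_0(b)+\lambda,h(b),c(b)\big)$.

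Let $W_0$ be the fibre of $W$ over $0\in\Delta$. We say that a point $x\in W_0(F)$ is \emph{marked} if $b(x)=\eta$ in $B(F)$.

\begin{itemize}
\item {\it Step 1: there is a marked point.}

Let $\tau$ be a local parameter of $\Delta$ at $0$, so that $\C(\Delta)\subset F((\tau))$. The function $(1-a_0)f$ vanishes at $\eta$, and its differential does not. By Hensel's lemma, $\eta$ lifts to a point of $B^0(F[[\tau]])$ at which $(1-a_0)f=\varepsilon$. At this point $a_0+\varepsilon/f=1$. So the form $N$ is isotropic over $F((\tau))$, and represents each $1/c_j$. Taking $u=0$, we get an $F((\tau))$-point of $Y$.

The $F((\tau))$-points of $Y$ whose image in $B$ specialises to $\eta$ thus form a non-empty set, which is open for the $\tau$-adic topology. As $Y$ is smooth and geometrically irreducible, this set is Zariski dense. It therefore contains a point $p$ such that $\iota$ is defined at $p$, $\psi$ is defined at $\iota(p)$, and $\psi(\iota(p))=p$. The point $\iota(p)$ lies in the open set over which $\pi$ is an isomorphism, so it gives an $F((\tau))$-point of $W$. Since $W$ is projective, this point specialises to an $F$-point of $W_0$, which is marked.

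\item {\it Step 2: if an irreducible closed subset $W'\subset W_0$ contains a marked point $x$, then $b(W')=\overline{D}$.}

If we had $\lambda(x)=0$, then $y(x)$ would be an $F$-point of $\overline{X}(a_0,h,c)$, contrary to Lemma \ref{Lem:D}. So $\lambda\neq0$ on a dense open subset of $W'$. On the other hand, the relation $\lambda\cdot(f\circ b)=\varepsilon$ shows that $\lambda$ vanishes at every point of $W_0$ which is mapped to $B^0\setminus D$. Hence $b(W')$ lies in the closed set $D\cup(B\setminus B^0)$. It is irreducible, closed and contains $\eta$, so it equals $\overline{D}$.

\item {\it Step 3: if a morphism $\gamma\colon\PP^1_F\to W_0$ sends one $F$-point to a marked point, it sends all $F$-points to marked points.}

Apply Step 2 to the closure of the image of $\gamma$. It shows that $b\circ\gamma$ is a morphism $\PP^1_F\to\overline{D}_F$ passing through the generic point $\eta$. As $D$ is not uniruled, this morphism is constant.
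\end{itemize}

Let $x$ be a marked point, and let $T'\subset W_0$ be the strict transform of $T\times\{0\}$. The morphism $T'\to T$ is proper and birational, and $T$ is smooth. By the Lang--Nishimura lemma, $\pi(x)\in T(F)$ lifts to a point $x'\in T'(F)$. (Apply the valuative criterion to a valuation of $F(T)$ centred at $\pi(x)$, with residue field $F$.) By Lemma \ref{Lem:Chains} and Step 3, the point $x'$ is marked. By Step 2, the unirational variety $T'$ dominates $\overline{D}$. This contradicts Lemma \ref{Lem:D}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:General}]
By Proposition \ref{Prp:Linear}, all the embeddings $\rho_\varepsilon$ satisfy the first assertion.

Let $H\notin\Fam$. Proposition \ref{Prp:Degeneration}, applied to all the $\PP^N$, shows that $Y_\varepsilon$ is retract rational for at most countably many $\varepsilon$. Now apply it to all the $T\times\PP^N$, where $T$ is a given smooth projective unirational variety. By Section \ref{Sec:Quot}, it follows that each stable birational class contains $Y_\varepsilon$ for at most countably many $\varepsilon$. The finite group $H$ has only countably many projective representations up to conjugation. So $\rho_\varepsilon(H)$ is stably linearizable for at most countably many $\varepsilon$.

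Remove from $\C$ these exceptional values, for all $H\notin\Fam$. On the remaining set, consider the equivalence relation generated by the pairs $(\varepsilon,\varepsilon')$ such that $K_\varepsilon^H$ and $K_{\varepsilon'}^H$ are stably isomorphic over $\C$ for some $H\notin\Fam$. Its classes are countable, so there are continuum many of them. Choosing one $\varepsilon$ in each class gives the required embeddings.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:Cyclic}]
Apply Theorem \ref{Thm:General} to the group $G\subset\mathrm{GL}(d-16,\C)$ generated by the scalar $e^{2i\pi/n}$, and to the family of its proper subgroups. The images of the generator have the two stated properties. They are pairwise not stably conjugate, since their quotients are pairwise not stably birational. Finally, there are at most continuum many classes, because this is the cardinality of $\Cr_d$.
\end{proof}

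\begin{remark}
The elements $g$ of Theorem \ref{Thm:Cyclic} lie in no connected affine algebraic subgroup of any $\Cr_N$. Indeed, an element of finite order of such a group lies in a torus, and tori are stably linearizable \cite[\S 2]{Pop}, so the quotient by $g$ would be stably rational. The phenomenon found by Popov for an involution thus occurs in $\Cr_{17}$ for every order.
\end{remark}

\begin{remark}
If $n$ is not a power of $2$, the unramified cohomology of the quotients in Theorem \ref{Thm:Cyclic} vanishes in positive degree, so it cannot detect their irrationality. Indeed, $X_\varepsilon$ becomes rational over $L^G(\sqrt{h})$, where $N$ is isotropic. It also becomes rational over $L^H$, where $H$ is a subgroup of odd prime index. These extensions of $L^G$ have coprime degrees. By restriction and corestriction, every unramified class of $K_\varepsilon^G/\C$ comes from an unramified class of $L^G/\C$, and $L^G$ is rational.
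\end{remark}

\end{document}
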